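\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Rectifiability of $p$-harmonic measure]{Rectifiability of $p$-harmonic measure in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{S:intro}

Since the theorem of F. and M. Riesz, a guiding problem of potential theory has been to decide from the shape of a domain whether its harmonic measure is absolutely continuous. In Euclidean space Dahlberg \cite{Dah} proved that this is so for Lipschitz domains. David and Jerison \cite{DJ} and Semmes \cite{Se} treated NTA (non-tangentially accessible) domains with Ahlfors regular boundary, and Lewis and Nystr\"om \cite{LN} extended that result to the $p$-Laplacian. The converse is a free boundary problem, and it was understood much later. Absolute continuity of harmonic measure implies rectifiability \cite{A7}, see also \cite{AAM}, and its scale invariant form implies uniform rectifiability \cite{HMU}, \cite{HLMN}, \cite{AHMNT}.

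In the Heisenberg group $\Hn$ the corresponding equation is
\begin{equation}\label{pharm}
\sum_{i=1}^{2n} X_i(|Xu|^{p-2}X_iu)=0,\qquad 1<p<\infty .
\end{equation}
For $p=2$, Capogna, Garofalo and Nhieu \cite{CGN1}, \cite{CGN2} proved absolute continuity in smooth NTA domains with a uniform outer ball condition, and Orponen and Villa \cite{OV} treated flag domains in $\mathbb H^1$. Garofalo and Phuc \cite{GP} showed that a positive solution of \eqref{pharm} which vanishes on a non-characteristic portion of a $C^{1,1}$ boundary does so exactly like the distance to the boundary. They left open for which domains the linear estimate from below holds, and they proposed to carry the study of absolute continuity over to $p\ne2$. Doubling of $p$-harmonic measure was later obtained in \cite{AN}. All these results go from the geometry of the boundary to the solution. We know of no earlier theorem which deduces rectifiability from harmonic measure in a non-Abelian Carnot group, even when $p=2$.

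The main purpose of this paper is to solve this free boundary problem when
\begin{equation}\label{range}
n\ge3,\qquad 1<p\le 2(n-1)^2+1 .
\end{equation}
This contains the range $1<p\le Q$ emphasized in \cite{GP}, where $Q=2n+2$ is the homogeneous dimension. In brief, we prove the following.
\begin{itemize}
\item[1)] The linear estimate from below holds, up to a null set, exactly at the vertices of interior cones. Absolutely continuous $p$-harmonic measure is rectifiable.
\item[2)] The weak $A_\infty$ condition implies quantitative rectifiability, with no connectivity assumption.
\item[3)] In a uniform domain with Ahlfors regular boundary, $p$-harmonic measure is in $A_\infty$ if and only if the domain is NTA.
\end{itemize}

We turn to precise statements; the geometric terms are defined in Section \ref{S:prelim}. Let $\cH$ be the $(Q-1)$-dimensional Hausdorff measure for the Carnot--Carath\'eodory distance $d$. We call an open set $\Om$ \emph{thick} if it satisfies the $p$-capacity density condition. NTA domains and open sets with Ahlfors regular boundary are thick, and for $p>Q$ every open set is. Given a ball $B$, let $\cP(B)$ be the class of continuous $u\ge0$ on $B$ which are $p$-harmonic in $\Om\cap B$ and vanish on $B\setminus\Om$. The \emph{$p$-harmonic measure} of $u$ is the nonnegative measure
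\[
\mu=\mu_u=\textstyle\sum_i X_i(|Xu|^{p-2}X_iu),
\]
which is supported on $\p\Om$. When $p=2$ and $u$ is the Green function, this is the usual harmonic measure.

\begin{thrm}\label{T:main}
Assume \eqref{range}. Let $\Om\subset\Hn$ be a thick open set and let $u\in\cP(B)$. For $\cH$-a.e. $x\in\p\Om\cap B$ there exist a unit vector $\nu\in\R^{2n}$ and numbers $a_+\ge a_-\ge0$ such that
\begin{equation}\label{expansion}
u(xh)=a_+(\nu\cdot z)^++a_-(\nu\cdot z)^-+o(\|h\|)\qquad\text{as } h=(z,t)\to e .
\end{equation}
The set where $a_+>0$ is rectifiable. Up to an $\cH$-null set, it is the set of those points of $\p\Om\cap B$ which are cone points of $\{u>0\}$.
\end{thrm}

The measure $\cH(\p\Om)$ is not assumed to be finite, or even $\sigma$-finite.

\begin{cor}\label{C:rect}
In the setting of Theorem \ref{T:main}, let $F\subset\p\Om\cap B$ be a Borel set of $\sigma$-finite $\cH$-measure. If $\mu|_F\ll\cH$, then $\mu|_F$ is carried by a rectifiable set.
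\end{cor}

Next let $\Om$ be bounded with Ahlfors regular boundary. Put $\sigma=\cH|_{\p\Om}$ and $\Delta(x,r)=\p\Om\cap B(x,r)$. For each $g\in\Om$ fix a Green function with pole $g$, and let $\mu^g$ be its $p$-harmonic measure on $\p\Om$. We say that $p$-harmonic measure is in \emph{weak} $A_\infty$ if there are $C,\vartheta>0$ and $K\ge4$ such that
\begin{equation}\label{wA}
\mu^g(F)\le C\Big(\frac{\sigma(F)}{\sigma(\Delta(x,r))}\Big)^{\vartheta}\mu^g(\Delta(x,2r))
\end{equation}
for all $g\in\Om$, $x\in\p\Om$, $r\le d(x,g)/K$ and all Borel sets $F\subset\Delta(x,r)$. It is in $A_\infty$ if $2r$ can be replaced by $r$.

\begin{thrm}\label{T:ur}
Assume \eqref{range}. Let $\Om\subset\Hn$ be a bounded open set with Ahlfors regular boundary which satisfies the interior corkscrew condition. If $p$-harmonic measure is in weak $A_\infty$, then $\p\Om$ satisfies the bilateral weak geometric lemma.
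\end{thrm}

In Euclidean space this conclusion is one of the equivalent definitions of uniform rectifiability \cite{DS}, so Theorem \ref{T:ur} is the counterpart of the main result of \cite{HLMN}. In the presence of Harnack chains we obtain a characterization.

\begin{thrm}\label{T:char}
Assume \eqref{range}. For a bounded uniform domain $\Om\subset\Hn$ with Ahlfors regular boundary the following are equivalent:
\begin{itemize}
\item[(i)] $p$-harmonic measure is in $A_\infty$;
\item[(ii)] $\p\Om$ satisfies the bilateral weak geometric lemma;
\item[(iii)] $\Om$ is an NTA domain.
\end{itemize}
The implications {\rm(ii)}$\Rightarrow${\rm(iii)}$\Rightarrow${\rm(i)} hold for all $n\ge2$ and $1<p<\infty$.
\end{thrm}

Let us explain the difficulty. The Euclidean arguments of Lewis and Vogel \cite{LV} and of \cite{HLMN} start from a Carleson measure estimate for the Hessian of $u$. That estimate holds because a power of $|\nabla u|$ is a subsolution of the linearized equation. In $\Hn$ this fails already for $p=2$, since the Bochner formula (see \cite{G}) contains a third order commutator term. Multiplying that formula by $u$ and integrating, one only controls the integral of
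\[
u\,\big(|XXu|^2-2n(Tu)^2\big),
\]
where $T$ is the vertical derivative. This quantity has no sign. For the harmonic function $u=t$ in $\{t>0\}$ it is everywhere negative.

Our main new tool is Theorem \ref{T:id}. We add to the Bochner field a second field which is tangent to the level sets of $u$, and hence costs nothing when one integrates against $u$. For a suitable combination the divergence is a positive definite form in the full horizontal Hessian. The same tangential device yields an infinite family of approximate conservation laws, Proposition \ref{P:cons}, and these force the blow-ups of $u$ to be unique. No singular integral, monotonicity formula or boundary Harnack inequality is used. (For the last of these in Euclidean uniform domains see \cite{Ha}.)

The search for a positive divergence is in the spirit of Jerison and Lee \cite{JL}. The use of a family of conservation laws to identify blow-ups follows an idea of De Lellis and Otto \cite{DO}. The implications from geometry to analysis are more traditional. They rest on the geometric theorems of \cite{CLY} and \cite{FOR}, and on a comparison of $u$ with a regularized distance, as in \cite{F} and \cite{FLM}.

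\begin{rmrk}
The restriction \eqref{range} is used only to obtain and apply Theorem \ref{T:id}. For $n=1,2$ no choice of the parameters makes the form \eqref{Q} positive. We do not know whether absolute continuity implies rectifiability in these two groups, or for $p$ beyond the range \eqref{range}.
\end{rmrk}

\section{Preliminaries}\label{S:prelim}

We write points of $\Hn=\R^{2n}\times\R$ as $g=(z,t)$, with identity $e$ and product
\[
(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12 z\cdot Jz'\big),\qquad J=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.
\]
The left-invariant fields $X_i=\p_{z_i}-\frac12(Jz)_i\p_t$ and $T=\p_t$ satisfy $[X_i,X_j]=J_{ij}T$ and $[X_i,T]=0$. Repeated indices are summed. For $V$ with values in $\R^{2n}$ we put $\dv V=X_iV_i$. The dilations are $\delta_r(z,t)=(rz,r^2t)$, and $\|g\|=d(e,g)\ge|z(g)|$. Unitary maps of $z$ are isometric automorphisms, and they act transitively on unit vectors. Once an open set $\Om$ is fixed, we write $d(g)=d(g,\p\Om)$.

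A \emph{vertical hyperplane} is a set $\{\nu\cdot z=c\}$ with $|\nu|=1$. An \emph{intrinsic Lipschitz domain} is a set
\begin{equation}\label{graph}
\cG=\{g\mid \nu\cdot z(g)>\psi(g)\},
\end{equation}
where $\psi:\Hn\to\R$ is $\kappa$-Lipschitz for some $\kappa<1$. Its boundary is an intrinsic Lipschitz graph in the sense of \cite{CLY}, \cite{FOR}. A set is \emph{rectifiable} if countably many such graphs cover it up to an $\cH$-null set. A point $x$ is a \emph{cone point} of an open set $O$ if, for some $|\nu|=1$, $0<\kappa<1$ and $r>0$,
\begin{equation}\label{cone}
\{xh\mid \nu\cdot z(h)>\kappa\|h\|,\ \|h\|<r\}\subset O .
\end{equation}

\begin{dfn}
An open set $\Om$ is \emph{thick} if $\operatorname{cap}_p(\overline B(x,r)\setminus\Om,B(x,2r))\ge cr^{Q-p}$ for all $x\in\p\Om$ and $r>0$. In the next conditions $x\in\p\Om$ and $0<r<\operatorname{diam}\Om$ are arbitrary. The boundary is \emph{Ahlfors regular} if $\sigma(\Delta(x,r))\approx r^{Q-1}$. The \emph{interior (exterior) corkscrew condition} asks that $B(x,r)$ contain a ball of radius $cr$ lying in $\Om$ (in $\Hn\setminus\Om$).

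A domain is \emph{uniform} if it satisfies the interior corkscrew condition, and if any $g,g'\in\Om$ with $d(g,g')\le L\min(d(g),d(g'))$ are joined by a chain of at most $C(L)$ balls in $\Om$, each of radius comparable to its distance from $\p\Om$. It is \emph{NTA} if it also satisfies the exterior corkscrew condition.
\end{dfn}

Ahlfors regularity implies thickness for every $p>1$, by the comparison between Hausdorff content and capacity \cite[Theorem 5.9]{HK}.

\begin{dfn}
With $\mathcal L$ ranging over vertical hyperplanes, let
\[
b\beta(x,r)=r^{-1}\inf_{\mathcal L}\Big(\sup_{\Delta(x,r)}d(\cdot,\mathcal L)+\sup_{\mathcal L\cap B(x,r)}d(\cdot,\p\Om)\Big).
\]
An Ahlfors regular boundary satisfies the \emph{bilateral weak geometric lemma} if for every $\ep>0$, $x_0\in\p\Om$ and $r_0<\operatorname{diam}\Om$,
\[
\int_0^{r_0}\sigma\big(\{x\in\Delta(x_0,r_0)\mid b\beta(x,r)>\ep\}\big)\frac{dr}{r}\le C_\ep r_0^{Q-1}.
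\]
\end{dfn}

For a measure $\mu$ put $\Theta(\mu,x)=\limsup_{r\to0}r^{1-Q}\mu(B(x,r))$.

\begin{lemma}\label{L:dens}
Let $\mu\ge0$ be a finite Borel measure.
\begin{itemize}
\item[(i)] $\Theta(\mu,\cdot)$ is finite $\cH$-a.e., and it vanishes $\cH$-a.e. on every $\mu$-null set.
\item[(ii)] If $F$ has $\sigma$-finite $\cH$-measure, then $\mu(F\cap\{\Theta(\mu,\cdot)=0\})=0$.
\item[(iii)] If $\pi$ is a finite signed measure and $f=d\pi/d\mu$, then $\Theta(|\pi-f(x)\mu|,x)=0$ for $\cH$-a.e. $x$ with $\Theta(\mu,x)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are the standard density theorems, valid in metric spaces \cite[2.10.19]{Fe}. For (iii) let $F_0$ be a $\mu$-null set carrying the singular part of $\pi$. By (i), the set $F_0\cap\{\Theta(\mu,\cdot)>0\}$ is $\cH$-null. For rational $q$ and $\ep>0$ let $F=\{|f-q|<\ep\}\setminus F_0$. The restriction of $|\pi-q\mu|$ to $F$ is at most $\ep\mu$. Its restriction to the complement has density zero $\cH$-a.e. on $F$. So $\Theta(|\pi-f(x)\mu|,x)\le2\ep\,\Theta(\mu,x)$ for $\cH$-a.e. $x\in F$, and (iii) follows.
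\end{proof}

\section{$p$-Harmonic functions}\label{S:pharm}

Let $A(\xi)=|\xi|^{p-2}\xi$. We freely use the comparison principle, the Caccioppoli inequality and the Harnack inequality \cite{CDG}. We also need the following known results.

\begin{thrm}\label{T:reg}
Let $1<p<\infty$ and let $u\ge0$ be $p$-harmonic in $B(g,r)$.
\begin{itemize}
\item[(i)] $Xu$ is locally H\"older continuous, with scale invariant estimates, and $|Xu(g)|\le Cu(g)/r$.
\item[(ii)] $u$ is smooth in $\{Xu\ne0\}$.
\item[(iii)] $|Xu|^p|XXu|^2$, extended by zero to $\{Xu=0\}$, is locally integrable.
\end{itemize}
\end{thrm}

Part (i) is due to Zhong and to Mukherjee and Zhong \cite{Z}, \cite{MZ}. For (ii) see \cite{C}, \cite{DM}. Part (iii) is Zhong's Caccioppoli inequality for the horizontal gradient, see \cite{Z} and \cite[Section 2]{MZ}. It is proved there uniformly for the regularized equations, and it passes to the limit on $\{Xu\neq0\}$ by (i) and lower semicontinuity.

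Let $\Om$ be thick and $u\in\cP(B)$. The Caccioppoli inequality for $(u-\ep)^+$ shows that $u$ is a subsolution in $W^{1,p}_{loc}(B)$, so $\mu=\dv A(Xu)$ is a nonnegative measure. Put $M(x,r)=\sup_{B(x,r)}u$. The Wiener estimate \cite{D}, \cite{BMS} gives $\alpha>0$ such that
\begin{equation}\label{holder}
M(x,s)\le C(s/r)^\alpha M(x,r),\qquad x\in\p\Om,\ s<r,\ B(x,r)\subset B .
\end{equation}
Suppose that $\Om$ is NTA, $u>0$ in $\Om\cap B$, and $B(x,Kr)\subset B$ with $K$ large. Then the Carleson estimate \cite{AS} and Harnack chains give
\begin{equation}\label{carleson}
M(x,2r)\approx M(x,r)\approx u(g)\qquad\text{if } g\in\Om,\ d(g)\approx d(g,x)\approx r .
\end{equation}
Of a Green function with pole $g$ we use only that it is nonzero, nonnegative and $p$-harmonic in $\Om\setminus\{g\}$, and that it vanishes continuously on $\p\Om$.

\begin{lemma}\label{L:comp}
Let $u_j\in\cP(B)$ be uniformly bounded, relative to uniformly thick sets $\Om_j$. A subsequence converges locally uniformly and in $W^{1,p}_{loc}(B)$ to a function $U$, and $\mu_{u_j}\to\mu_U:=\dv A(XU)$ weakly.
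\end{lemma}

\begin{proof}
Equicontinuity follows from \eqref{holder} and the interior estimates. The energies and the measures are locally bounded by the Caccioppoli inequality. Testing with $\zeta(u_i-u_j)$, where $\zeta\ge0$ is a cutoff, we find
\[
\int\zeta\,(A(Xu_i)-A(Xu_j))\cdot X(u_i-u_j)\le C\sup_{\operatorname{supp}\zeta}|u_i-u_j| .
\]
By the usual monotonicity inequalities for $A$, the gradients converge in $L^p_{loc}$.
\end{proof}

The next estimate goes back, in Euclidean space, to \cite{EL}.

\begin{lemma}\label{L:EL}
If $\Om$ is thick, $x\in\p\Om$ and $u\in\cP(B(x,2r))$, then
\[
C^{-1}M(x,r/2)^{p-1}\le r^{p-Q}\mu(B(x,r))\le CM(x,2r)^{p-1}.
\]
\end{lemma}

\begin{proof}
The second inequality follows from the Caccioppoli inequality. For the first, we note that for $y\in\p\Om$
\begin{equation}\label{weakEL}
M(y,s)\ge\ep M(y,2s)\quad\Longrightarrow\quad \mu(B(y,2s))\ge c_\ep s^{Q-p}M(y,2s)^{p-1}.
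\end{equation}
Otherwise Lemma \ref{L:comp} would produce a nonzero $p$-harmonic function $U\ge0$ in $B(e,2)$ with $U(e)=0$, against the Harnack inequality.

We may assume $M(x,r/2)>0$. Let $g$ maximize $(r-d(\cdot,x))^Lu$ on $\overline B(x,r)$, and put $s=r-d(g,x)$. If $L$ is large, then $B(g,s/8)$ contains a point $y\in\p\Om$. Indeed, if it did not, moving $g$ by $s/16$ along a geodesic towards $x$ would multiply the weight by $(17/16)^L$, and divide $u$ by at most the Harnack constant. By maximality, $u\le2^Lu(g)$ in $B(g,s/2)\supset B(y,s/3)$, and $u(g)\ge(r/2s)^LM(x,r/2)$. Thus \eqref{weakEL}, with radius $s/6$, gives
\[
\mu(B(x,r))\ge cs^{Q-p}u(g)^{p-1}\ge cr^{Q-p}M(x,r/2)^{p-1},
\]
provided that also $L(p-1)\ge Q-p$.
\end{proof}

\section{Divergence identities}\label{S:id}

In this section $u\ge0$ is $p$-harmonic, and we work in the open set where $Xu\ne0$. We use the notation
\[
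\xi=Xu,\quad \rho=|\xi|,\quad N=\xi/\rho,\quad \tau=JN,\quad w=Tu,\quad H_{ij}=X_iX_ju .
\]
Thus $H-H^{\mathsf T}=wJ$. Let $\Pi$ be the orthogonal projection onto the $J$-invariant space $\{N,\tau\}^\perp$, and let
\[
J^0=J\Pi=J-\tau\otimes N+N\otimes\tau .
\]
We define scalars $a,b,\beta$, vectors $P,R\in\{N,\tau\}^\perp$ and a symmetric matrix $S$ by
\begin{equation}\label{frame}
\begin{aligned}
HN&=aN+\beta\tau+P, & H\tau&=(\beta-w)N+b\tau+R,\\
H^{\mathsf T}N&=aN+(\beta-w)\tau+P,\quad & H^{\mathsf T}\tau&=\beta N+b\tau+R,
\end{aligned}
\end{equation}
and $\Pi H\Pi=S+\frac w2J^0$. We split $S=S^++S^-$ orthogonally, where $S^+$ commutes and $S^-$ anticommutes with $J^0$. Equation \eqref{pharm} reads
\begin{equation}\label{pde}
(p-1)a+b+\tr S=0 .
\end{equation}
Direct differentiation gives
\begin{equation}\label{first}
\begin{gathered}
X\rho=HN,\qquad \rho X_iN_j=H_{ij}-(X_i\rho)N_j,\\
\rho\dv N=b+\tr S,\qquad \rho\dv\tau=nw-\beta .
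\end{gathered}
\end{equation}
Since $J^0$ is antisymmetric, $J^0_{il}X_iX_l=\frac12J^0_{il}J_{il}T=(n-1)T$. Hence for every smooth $\R^{2n}$-valued function $Y$,
\begin{equation}\label{tang}
\dv(J^0HY)=(n-1)\,Y\cdot Xw+(X_iJ^0_{il})(HY)_l+J^0_{il}H_{lj}X_iY_j .
\end{equation}
The field $J^0HY$ is orthogonal to $Xu$. Formula \eqref{tang} therefore lets us cancel a third order term $Y\cdot Xw$ by a field tangent to the level sets.

\begin{lemma}\label{L:two}
The fields
\[
V_1=(p-1)aN+(\beta-2w)\tau+P,\qquad V_2=JR-(n-1)w\tau
\]
satisfy
\begin{align}
\rho\dv V_1&=(p-1)(2-p)a^2+b^2+\beta^2+|P|^2+2|R|^2+|S|^2-\tfrac{3n-1}2w^2,\label{V1}\\
\rho\dv V_2&=|S^-|^2-|S^+|^2+b\tr S-|R|^2-(n-1)(n-\tfrac12)w^2.\label{V2}
\end{align}
\end{lemma}

\begin{proof}
Write $A=A(\xi)$, so that $X_jA_i=\rho^{p-2}(\delta_{il}+(p-2)N_iN_l)H_{jl}$. By \eqref{frame},
\[
\xi_jX_jA=\rho^{p-1}(V_1+w\tau).
\]
Since $\dv A=0$, we have $X_iX_jA_i=J_{ij}TA_i$, and so $\xi_jX_iX_jA_i=\rho^{p-1}\tau\cdot Xw$. We take the divergence of the displayed identity and divide by $\rho^{p-2}$. The term $\rho\,\tau\cdot Xw$ occurs on both sides. With $q=\beta(\beta-w)+|P|^2$, what remains is
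\[
\tr H^2+(p-2)(a^2+q)=\rho\dv V_1+w(nw-\beta)+(p-1)\big((p-1)a^2+q\big).
\]
Since $\tr H^2=a^2+b^2+2q+2|R|^2+|S|^2-\frac{n-1}2w^2$, this proves \eqref{V1}.

For \eqref{V2} we use \eqref{tang} with $Y=\tau$, so that $J^0HY=JR$. We compute $\rho$ times each of the three terms on its right-hand side. The first gives
\begin{equation}\label{t1}
(n-1)\rho\dv(w\tau)-(n-1)w(nw-\beta).
\end{equation}
For the second, \eqref{first} yields $\rho\,\tau_iX_iN=b\tau+R$ and $\rho\,N_iX_i\tau=-(\beta-w)N+JP$. Hence the vector with components $\rho X_iJ^0_{il}$ equals
\[
-(nw-\beta)N-(b\tau+R)+(b+\tr S)\tau-(\beta-w)N+JP,
\]
that is, $-(n-1)wN+(\tr S)\tau-R+JP$. Its product with $H\tau$ is
\begin{equation}\label{t2}
-(n-1)w(\beta-w)+b\tr S-|R|^2-P\cdot JR .
\end{equation}
For the third we have $\rho X_i\tau_j=J_{jk}H_{ik}-(X_i\rho)\tau_j$, which gives
\[
-J^0_{il}J_{kj}H_{ik}H_{lj}-P\cdot JR .
\]
We insert $J_{kj}=J^0_{kj}+\tau_kN_j-N_k\tau_j$ and use
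\[
J^0_{il}J^0_{kj}H_{ik}H_{lj}=|S^+|^2-|S^-|^2+\tfrac{n-1}2w^2,\qquad J^0_{il}(R_iP_l-P_iR_l)=-2P\cdot JR .
\]
The third term is therefore
\begin{equation}\label{t3}
|S^-|^2-|S^+|^2-\tfrac{n-1}2w^2+P\cdot JR .
\end{equation}
Adding \eqref{t1}, \eqref{t2} and \eqref{t3} we obtain \eqref{V2}.
\end{proof}

From now on we fix
\[
m=2n(n-1),\qquad \cE=u\,\rho^{m-1}|H|^2,
\]
with $\cE=0$ where $Xu=0$ and outside $\Om$. Under \eqref{range} we have $m-1\ge p$.

\begin{thrm}\label{T:id}
Assume \eqref{range}. There is a smooth field $W$ on $\{Xu\ne0\}$ such that
\[
\dv W\ge c\,\cE,\qquad |W|\le C\big(u\rho^m|H|+\rho^{m+2}\big),
\]
where $c,C>0$ depend only on $n$ and $p$.
\end{thrm}

\begin{proof}
Let $V=\rho^m(V_1-\lambda V_2)$. By Lemma \ref{L:two} and $X\rho=aN+\beta\tau+P$, we have $\dv V=\rho^{m-1}\mathcal Q$, where
\begin{equation}\label{Q}
\begin{aligned}
\mathcal Q={}&(p-1)(m+2-p)a^2+b^2-\lambda b\tr S+(1+\lambda)|S^+|^2\\
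&+(m+1)|P|^2-\lambda m\,P\cdot JR+(2+\lambda)|R|^2\\
&+(m+1)\beta^2+m\big(\lambda(n-1)-2\big)\beta w+\big(\lambda(n-1)(n-\tfrac12)-\tfrac{3n-1}2\big)w^2\\
&+(1-\lambda)|S^-|^2 .
\end{aligned}
\end{equation}
We eliminate $a$ by \eqref{pde}. Since $\tr S=\tr S^+$, the four lines involve separate variables. Consider first $\lambda=\lambda_0=2/(n-1)$.

The first term equals $\big(\frac{m+1}{p-1}-1\big)(b+\tr S)^2$. By \eqref{range}, $\frac{m+1}{p-1}\ge\frac n{n-1}$, so this is at least $\frac{\lambda_0}2(b+\tr S)^2$. The first line is thus at least $b^2+|S^+|^2$. The second line is positive definite because
\[
\lambda_0^2m^2=16n^2<16n^2+\tfrac{8n}{n-1}=4(m+1)(2+\lambda_0).
\]
The third line equals $(m+1)\beta^2+\frac{n-1}2w^2$.

These three forms remain positive definite for $\lambda$ slightly smaller than $\lambda_0$. Since $n\ge3$, such a $\lambda$ is less than $1$. We fix it, and obtain $\mathcal Q\ge c|H|^2$.

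As $V_2\perp\xi$, we have $V\cdot\xi=(p-1)\rho^{m+1}a$. On the other hand,
\[
\dv(\rho^{m+1}\xi)=A\cdot X(\rho^{m+3-p})=(m+3-p)\rho^{m+1}a .
\]
Therefore $W=uV-\frac{p-1}{m+3-p}\rho^{m+1}\xi$ satisfies $\dv W=u\dv V=u\rho^{m-1}\mathcal Q$.
\end{proof}

\begin{prop}\label{P:cons}
For every $\phi\in C_0^\infty(\R^{2n}\setminus\{0\})$ there is a smooth field $W_\phi$, vanishing wherever $\xi\notin\operatorname{supp}\phi$, such that
\[
|W_\phi-\phi(\xi)A(\xi)|\le C_\phi\,u|H|,\qquad |\dv W_\phi|\le C_\phi\,\cE .
\]
\end{prop}

\begin{proof}
Let $A'$ be the symmetric matrix $DA(\xi)$, so that $A'\xi=(p-1)A$. On the support of $\phi$ we have $\rho\approx1$, and always $|w|\le2|H|$. We have
\[
(A'X\xi_j)_i=X_jA_i+w(A'J)_{ij},\qquad X_iX_jA_i=J_{ij}TA_i=(A'J)_{ij}X_iw .
\]
It follows that
\[
\dv\big(A'X(\phi(\xi))\big)=2\,(A'J\nabla\phi(\xi))\cdot Xw+O(|H|^2).
\]
Put $Y=\frac2{n-1}A'J\nabla\phi(\xi)$ and $V=\frac1{p-1}\big(A'X(\phi(\xi))-J^0HY\big)$. Then $|V|\le C|H|$, and $|\dv V|\le C|H|^2$ by \eqref{tang}. Moreover $V\cdot\xi=A\cdot X(\phi(\xi))=\dv(\phi(\xi)A)$. So $W_\phi=\phi(\xi)A-uV$ has divergence $-u\dv V$.
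\end{proof}

\section{Square functions and blow-ups}\label{S:blow}

In this section we assume \eqref{range}, that $\Om$ is thick, and that
\begin{equation}\label{L}
x_0\in E\subset\p\Om,\qquad u\in\cP(B(x_0,100)),\qquad u\le\Lambda d_E\ \text{ in }B(x_0,100),
\end{equation}
where $d_E=d(\cdot,E)$. Constants may depend on $n,p,\Lambda$ and the thickness constant.

Let $\eta$ be the continuous function which is $0$ on $(-\infty,1/2]$, $1$ on $[1,\infty)$, and linear in between. Let $0\le\zeta\le1$ be a Lipschitz cutoff, equal to $1$ on $B(x_0,2)$ and supported in $B(x_0,3)$. For $\gamma\in\{\frac1{10},\frac1{11},\dots\}$ put $\chi=\zeta\,\eta(d/(\gamma d_E))$ in $\Om$. We define $Z_{\phi,\gamma}=\chi^2W_\phi$ in $\Om$, and $Z_{\phi,\gamma}=0$ elsewhere.

\begin{prop}\label{P:sq}
One has
\begin{equation}\label{sq}
\int_{B(x_0,2)\cap\{d\ge\gamma d_E\}}\cE\,dg\le C_\gamma .
\end{equation}
Moreover, $\pi_{\phi,\gamma}=\dv Z_{\phi,\gamma}$ is a signed measure on $\Hn$ of total variation at most $C_{\phi,\gamma}$.
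\end{prop}

\begin{proof}
For $0<s<1$ the function $\chi_s=\chi\,\eta(d/s)$ is Lipschitz with compact support in $\Om$. On its support $\rho\le Cu/d\le C_\gamma$. Also $|X\chi_s|\le C+Cd^{-1}1_{\mathcal T}$, where
\[
\mathcal T=\Om\cap B(x_0,3)\cap\big(\{\gamma d_E/2\le d\le\gamma d_E\}\cup\{s/2\le d\le s\}\big).
\]
By Lemma \ref{L:EL}, $u(g)^{p-1}\le Cd(g)^{p-Q}\mu(B(g,3d(g)))$ on $\mathcal T$. If $g\in\mathcal T$ and $y\in B(g,3d(g))$, then $d(g)\approx\gamma d_E(y)$ or $d(g)\approx s$. Hence by Fubini's theorem
\begin{equation}\label{trans}
\int_{\mathcal T}\Big(\frac ud\Big)^{p-1}\frac{dg}d\le C\int_{B(x_0,12)}\int_{\{g\in\mathcal T\mid d(g,y)<3d(g)\}}\frac{dg}{d(g)^Q}\,d\mu(y)\le C\mu(B(x_0,12))\le C .
\end{equation}
Since $m+2\ge p-1$, this gives
\begin{equation}\label{cut}
\int\big(u\rho^{m+1}|X\chi_s|^2+\rho^{m+2}|X\chi_s|\big)\,dg\le C_\gamma .
\end{equation}

We integrate $\dv W$ against $\chi_s^2\,\eta(\rho/\ep)$. The term in which $\eta(\rho/\ep)$ is differentiated is at most
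\[
C\int_{\{0<\rho<\ep\}}\chi_s^2\big(\cE+\rho^{m+1}|H|\big).
\]
It tends to $0$ with $\ep$, by Theorem \ref{T:reg}(iii) and $m-1\ge p$. For the same reason $\int\chi_s^2\cE$ is finite. Thus
\begin{equation}\label{absorb}
\int\chi_s^2\,\cE\le C\int\chi_s|X\chi_s|\big(u\rho^m|H|+\rho^{m+2}\big).
\end{equation}
By Young's inequality and \eqref{cut}, both sides of \eqref{absorb} are at most $C_\gamma$. Letting $s\to0$ proves \eqref{sq}.

Since $\rho\approx1$ on its support, $|W_\phi|\le C_\phi(u\rho^m|H|+\rho^{m+2})$. So the $L^1$ norm of $\dv(\chi_s^2W_\phi)$ is controlled by the two sides of \eqref{absorb}, uniformly in $s$. Finally, $\chi_s^2W_\phi\to Z_{\phi,\gamma}$ in $L^1$ by dominated convergence.
\end{proof}

For $x\in E\cap B(x_0,1)$ and $r\le\gamma$ put
\[
e_\gamma(x,r)=r^{1-Q}\int_{B(x,r/\gamma)\cap\{d\ge\gamma r\}}\cE\,dg .
\]
The region of integration lies in $B(x_0,2)\cap\{d\ge\gamma^2d_E\}$. We \emph{rescale at} $(x,r)$ by replacing $u$ with $u(x\delta_rh)/r$, a field $Z$ with $Z(x\delta_rh)$, and a measure $\pi$ with $F\mapsto r^{1-Q}\pi(x\delta_rF)$. These operations commute with taking gradients and divergences.

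We fix a countable family $\Phi=\{\phi_1,\phi_2,\dots\}$ which is uniformly dense in $C_0^\infty(\R^{2n}\setminus\{0\})$. In the next lemma $\Om$, $u$ and $E$ may depend on $j$, with uniform constants.

\begin{lemma}\label{L:blow}
Let $x_j\in E\cap B(x_0,1)$ and $r_j\to0$. Suppose that the rescalings $U_j$ of $u$ at $(x_j,r_j)$ converge locally uniformly to $U\not\equiv0$. Assume that for every $\gamma$ and every $\phi\in\Phi$:
\begin{itemize}
\item[(a)] $e_\gamma(x_j,r_j)\to0$;
\item[(b)] for some number $c_{\phi,\gamma}$, the rescalings of $\pi_{\phi,\gamma}-c_{\phi,\gamma}\mu$ tend to $0$ as distributions.
\end{itemize}
Then $U$ has one of the two forms
\begin{equation}\label{models}
a_+(\nu\cdot z-c)^+\quad(c\ge0),\qquad\quad a_+(\nu\cdot z)^++a_-(\nu\cdot z)^-,
\end{equation}
with $a_\pm>0$ and $|\nu|=1$. In particular, the support of $\mu_U$ is a vertical hyperplane. The set of values of $XU$ on $\{U>0\}$ is determined by the numbers $c_{\phi,\gamma}$.
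\end{lemma}

\begin{proof}
By Theorem \ref{T:reg}(i), $XU_j\to XU$ locally uniformly in $\{U>0\}$. By (a), $XXU_j\to0$ in $L^2$ on compact subsets of $\{U>0,\ XU\ne0\}$. So $XU$ is locally constant on this set.

Let $O$ be a component of $\{U>0\}$. Since $U(e)=0$, the boundary of $O$ is not empty, and $U$ is not constant on $O$. The subset of $O$ where $XU$ takes a given nonzero value is open and relatively closed. Hence $U$ agrees on $O$ with a nonconstant affine function $\ell$ of $z$. As $\ell=0$ on $\p O$, we get $O=\{\ell>0\}$. Disjoint half-spaces have opposite normals. Therefore $U=\sum_i\ell_i^+$ with one or two terms, and in the latter case the vectors $\xi_i=X\ell_i$ point in opposite directions.

Let $Z_j$ and $\chi_j$ be the rescalings of $Z_{\phi,\gamma}$ and $\chi$, and let $d_j$ be the rescaled distance to the boundary. We claim that for every $L$
\begin{equation}\label{Zlim}
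\lim_{\gamma\to0}\ \limsup_{j\to\infty}\int_{B(e,L)}|Z_j-\phi(XU)A(XU)|\,dh=0 .
\end{equation}
Indeed, by Proposition \ref{P:cons},
\[
|Z_j-\chi_j^2\phi(XU_j)A(XU_j)|\le C\chi_j^2\,(U_j\cE_j)^{1/2},
\]
where $\cE_j$ is computed from $U_j$. Fix $s>0$. On $B(e,L)\cap\{d_j\ge s\}$ the right-hand side tends to $0$ in $L^1$, by (a). On $B(e,L)\cap\{d_j<s\}$ its integral is at most $C_{\gamma,L}\sqrt s$. This is because $U_j\le C_\gamma s$ there on the support of $\chi_j$, while $\int_{B(e,L)}\chi_j^2\cE_j\le C_{\gamma,L}$ by \eqref{sq}, applied with $\gamma/2$ after rescaling at $(x_j,Lr_j)$. So the right-hand side tends to $0$ in $L^1(B(e,L))$.

Next, by Lemma \ref{L:comp}, the bounded fields $\phi(XU_j)A(XU_j)$ tend in $L^1_{loc}$ to $\phi(XU)A(XU)$, which vanishes a.e. on $\{U=0\}$. Finally, $\chi_j(h)=1$ for large $j$ whenever $d(h,\{U=0\})>\gamma\|h\|$, and these points exhaust $\{U>0\}$ as $\gamma\to0$. This proves \eqref{Zlim}.

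Let $\mathcal S_i$ be Lebesgue measure on the hyperplane $\{\ell_i=0\}$. Then $\mu_U=\sum_i|\xi_i|^{p-1}\mathcal S_i\ne0$. By (b) and \eqref{Zlim}, the limit $c_\phi=\lim_{\gamma\to0}c_{\phi,\gamma}$ exists and $\dv(\phi(XU)A(XU))=c_\phi\mu_U$. In other words,
\[
\sum_i\phi(\xi_i)|\xi_i|^{p-1}\mathcal S_i=c_\phi\sum_i|\xi_i|^{p-1}\mathcal S_i\qquad\text{for all }\phi\in\Phi .
\]
Two distinct hyperplanes would give $\phi(\xi_1)=c_\phi=\phi(\xi_2)$ for all $\phi\in\Phi$, which is impossible. Together with $U(e)=0$ this proves \eqref{models}. Moreover, $c_\phi$ is the integral of $\phi$ against a probability measure whose support is $\{\xi_i\}$. So the numbers $c_\phi$ determine this set.
\end{proof}

\section{Intrinsic Lipschitz domains}\label{S:lip}

Here we prove the estimate needed to pass from geometry to analysis. In this section $n\ge2$ and $1<p<\infty$. Let $\cG$ be as in \eqref{graph}, with $\nu=e_1$. The symbols $d(g)$, $\sigma$, $\Delta$, $\cP$ refer to $\cG$, and constants depend on $n,p,\kappa$.

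The Lipschitz function $q=(z_1-\psi)/(1-\kappa)$ satisfies $X_1q\ge1$, and $d\le q\le Cd$ in $\cG$. The domain is NTA at all scales. Corkscrew points are found along the integral lines of $X_1$. Harnack chains exist because flowing two points of $\cG$ at distance $r$ along $X_1$ for a time $Lr$ puts them at distance $O(\sqrt L\,r)$ from each other, and at least $cLr$ from $\p\cG$.

We use the following facts from \cite[Theorem 1.2 and Lemma 3.2]{CLY}. The boundary $\p\cG$ is Ahlfors regular. In the coordinates $g=x\exp(sX_1)$, with $x\in\p\cG$, one has $dg\approx d\sigma(x)\,ds$. Finally, if
\[
\beta_2(x,r)^2=\inf_{\mathcal L}\ r^{-Q-1}\int_{\Delta(x,r)}d(y,\mathcal L)^2\,d\sigma(y),
\]
with $\mathcal L$ ranging over vertical hyperplanes, then
\begin{equation}\label{SGL}
\int_0^{r_0}\int_{\Delta(x_0,r_0)}\beta_2(x,r)^2\,d\sigma(x)\frac{dr}r\le Cr_0^{Q-1}.
\end{equation}

\begin{lemma}\label{L:field}
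Let $x_0\in\p\cG$ and $0<s<1$. There exist on $\cG$ a smooth function $D\approx d$, a smooth field $Y$ and a bounded function $\ep\ge0$ such that, with constants independent of $s$:
\begin{itemize}
\item[(i)] $\dv Y=0$, and $Y=e_1$ on $\{q\le s\}$;
\item[(ii)] at each point there is a vector $v$ with $|v|\approx1$ and $|XD-v|+|Y-A(v)|\le C\ep$;
\item[(iii)] $\int_{B(x_0,3)\cap\{q\ge s/2\}}\ep^2d^{-1}\,dg\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $z=(z_1,z')$. By the coordinates above, the image of $\sigma|_{\Delta(x,r)}$ under $z'$ is at most $Cr^2dz'$. Hence every affine function $\ell$ of $z'$ satisfies
\begin{equation}\label{nondeg}
\sup_{B(x,r)}\ell^2\le Cr^{1-Q}\int_{\Delta(x,r)}\ell^2\,d\sigma .
\end{equation}

Take a Whitney cover $B_j=B(g_j,r_j)$ of $\cG$ with $r_j=d(g_j)/100$, and a partition of unity $\zeta_j\in C_0^\infty(2B_j)$ with the usual derivative bounds. Let $\Delta_j$ be the surface ball of radius $Lr_j$ about a boundary point nearest to $g_j$, where $L$ is a large constant. Among the affine functions of $z$ with $X_1\ell=1$, let $\ell_j$ minimize $r_j^{-Q-1}\int_{\Delta_j}\ell^2d\sigma$, and call the minimum $\alpha_j^2$.

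Comparison with $z_1-z_1(g_j)$ and \eqref{nondeg} give $\alpha_j\le C$ and $|X\ell_j|\le C$. If $\beta_2(\Delta_j)$ is small, then \eqref{nondeg} shows that the unit normal of an optimal hyperplane has first component bounded away from zero. Thus $\alpha_j\le C\beta_2(\Delta_j)$ in all cases. If $\alpha_j$ is below a small constant, then the Lipschitz function $\ell_j$ is a small multiple of $r_j$ on $\frac12\Delta_j$. Following the lines of $X_1$ we get $\ell_j\approx r_j$ on $2B_j$. For the remaining $j$ we obtain the same property by adding $Cr_j$ to $\ell_j$. When $2B_i$ meets $2B_j$, \eqref{nondeg} gives
\begin{equation}\label{neigh}
|\ell_i-\ell_j|+r_j|X\ell_i-X\ell_j|\le C(\alpha_i+\alpha_j)r_j\quad\text{on }2B_j .
\end{equation}

For $f$ with values in $\R^{2n}$ define
\[
\mathcal Rf=X_1^2f+(X_1X_kf_k-2X_kX_1f_k)\,e_1 .
\]
Then $\dv\mathcal Rf=[X_1,[X_1,X_k]]f_k=0$. Put $c_j=|X\ell_j|^{-p/(p-1)}$ and $v_j=c_jX\ell_j$, so that $A(v_j)\cdot X\ell_j=1$. A direct computation gives $e_1+\mathcal R(\frac12\ell_j^2A(v_j))=A(v_j)$. We set
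\[
D=\sum_j\zeta_jc_j\ell_j,\qquad Y=e_1+\mathcal R\Big(\sum_{r_j\ge s}\tfrac12\zeta_j\ell_j^2A(v_j)\Big),\qquad \ep=1_{\{d\le200s\}}+\sum_j\alpha_j1_{2B_j}.
\]
Property (i) is clear. Property (ii), with $v=v_j$ on $2B_j$, follows from \eqref{neigh}. Property (iii) follows from \eqref{SGL}.
\end{proof}

\begin{prop}\label{P:lip}
There is $K$ with the following property. If $x_0\in\p\cG$, and $u\in\cP(B(x_0,K))$ is positive in $\cG\cap B(x_0,K)$ with $M(x_0,1)=1$, then
\[
\int_{\Delta(x_0,1)}\log^-\frac{d\mu}{d\sigma}\,d\sigma\le C .
\]
In particular $d\mu/d\sigma>0$ a.e. on $\Delta(x_0,1)$, and $\mu(F)\ge c(\omega)>0$ whenever $F\subset\Delta(x_0,1)$ and $\sigma(F)\ge\omega>0$.
\end{prop}

\begin{proof}
Let $\zeta,\eta$ be as in Section \ref{S:blow}. For small $s$ put
\[
\Psi=\zeta\,\eta(q/s),\qquad f=\log(u/D),\qquad \Xi=D\,Xu/u .
\]
Then $\int|X\Psi|\le C$. On $\cG\cap B(x_0,3)$ we have $|\Xi|\le C$ and $Xf=(\Xi-XD)/D$. By \eqref{carleson} and Harnack chains, $|f|\le C(1+|\log d|)$ there, and this is integrable. Testing the equation with $\Psi(D/u)^{p-1}$ gives
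\[
(p-1)\int\Psi\,A(\Xi)\cdot Xf=\int A(\Xi)\cdot X\Psi=O(1).
\]
Since $Y$ is bounded, Lemma \ref{L:field}(i) gives
\[
\int\Psi\,Y\cdot Xf=-\int f\zeta\,X_1(\eta(q/s))+O(1).
\]
For $|v|\approx1$ and $|\Xi|\le C$ we have $(A(\Xi)-A(v))\cdot(\Xi-v)\ge c|\Xi-v|^2$ and $|A(\Xi)-A(v)|\le C|\Xi-v|$. By (ii) and Young's inequality, $(A(\Xi)-Y)\cdot(\Xi-XD)\ge-C\ep^2$. Subtracting the two identities and using (iii), we find
\[
\int f\zeta\,X_1(\eta(q/s))\,dg\ge-C .
\]
Here $X_1(\eta(q/s))\approx s^{-1}1_{\{s/2<q<s\}}$. Since $f^+\le C(u/d)^{p-1}$, the contribution of $f^+$ is bounded, exactly as in \eqref{trans}. So the contribution of $f^-$ is bounded too.

On the part of this layer which lies on the line of $X_1$ through $x\in\p\cG$ we have $u/D\le CM(x,s)/s$. Lemma \ref{L:EL} now yields
\[
\int_{\Delta(x_0,1)}\log^-\frac{\mu(\Delta(x,2s))}{\sigma(\Delta(x,2s))}\,d\sigma(x)\le C .
\]
We let $s\to0$ and apply Fatou's lemma. The last assertion follows from Chebyshev's inequality.
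\end{proof}

\section{Proof of Theorem \ref{T:main} and Corollary \ref{C:rect}}\label{S:main}

\begin{proof}[Proof of Theorem \ref{T:main}]
Put $\theta(x,r)=M(x,r)/r$, a continuous function of $r$. By Lemma \ref{L:EL},
\begin{equation}\label{thetas}
\limsup_{r\to0}\theta(x,r)^{p-1}\approx\Theta(\mu,x).
\end{equation}
Where $\Theta(\mu,x)=0$, the expansion \eqref{expansion} holds with $a_\pm=0$. The set where $\Theta(\mu,x)=\infty$ is $\cH$-null. The remaining points are covered by countably many sets $E$ which, after a dilation, satisfy \eqref{L} and lie in $B(x_0,1)$.

Fix such an $E$. By \eqref{sq}, the restriction of $\cE\,dg$ to $B(x_0,2)\cap\{d\ge\gamma^2d_E\}$ is a finite measure, and it vanishes on $\p\Om$. We apply Lemma \ref{L:dens}(i) to these measures, and Lemma \ref{L:dens}(iii) to the measures $\pi_{\phi,\gamma}$. It follows that at $\cH$-a.e. $x\in E$ the hypotheses (a) and (b) of Lemma \ref{L:blow} hold along every sequence $r_j\to0$, with $x_j=x$ and
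\[
c_{\phi,\gamma}=\frac{d\pi_{\phi,\gamma}}{d\mu}(x).
\]
These numbers do not depend on the sequence. The rescalings of $u$ at $x$ are precompact, and by \eqref{thetas} some limit is nonzero. All nonzero limits have the form \eqref{models}, with the same set of gradients.

If this set has two elements, then there is only one nonzero limit. The limit points of $\theta(x,r)$ form an interval contained in $\{0,\max(a_+,a_-)\}$. So zero is not a limit, and \eqref{expansion} follows.

Otherwise every limit is zero or $a_+(\nu\cdot z-c)^+$, with $a_+,\nu$ fixed and $c\ge0$. For the latter function the quotient $\theta$ at radius $s$ equals $a_+(1-c/s)^+$. The set of limits is dilation invariant, so $\limsup\theta(x,r)=a_+$. Suppose that $\liminf\theta(x,r)<\theta_0<a_+$. Then we can find $r_j'<r_j\to0$ with
\[
\theta(x,r_j')\to a_+,\qquad\theta(x,r_j)=\theta_0,\qquad\theta(x,\cdot)\ge\theta_0\ \text{ on }[r_j',r_j].
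\]
Since $M$ is increasing, $\limsup r_j'/r_j\le\theta_0/a_+<1$. A limit along $r_j$ therefore has $a_+(1-c)=\theta_0$, whence $c>0$, and also $a_+(1-c/s)\ge\theta_0$ for some $s<1$. This is a contradiction. So $\theta(x,r)\to a_+$, and the only limit is $a_+(\nu\cdot z)^+$. This proves \eqref{expansion}.

The set where \eqref{expansion} holds with $a_+>0$ splits into countably many pieces $F$ with the following properties. The vector $\nu(x)$ stays within $1/10$ of a fixed unit vector $\nu_0$, and the error in \eqref{expansion} is at most $a_+(x)\|h\|/10$ for $\|h\|\le\operatorname{diam}F$. If $x,y\in F$, then $u(y)=0$ forces $\nu_0\cdot(z(y)-z(x))\le d(x,y)/2$. Hence $F$ lies in the boundary of the domain \eqref{graph} with direction $\nu_0$ and
\begin{equation}\label{mcshane}
\psi(g)=\inf_{x\in F}\big(\nu_0\cdot z(x)+\kappa\,d(g,x)\big),
\end{equation}
where $\kappa=1/2$. This proves rectifiability.

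It is clear from \eqref{expansion} that a point with $a_+>0$ is a cone point of $\{u>0\}$. Conversely, the cone points on $\p\Om$ split into countably many pieces $F$ on which \eqref{cone} holds with fixed $\nu_0,\kappa,r$. We can arrange that $F\subset B(x_0,r/L^2)$, where $x_0\in F$, $B(x_0,r)\subset B$, and $L$ is large in terms of $n,p,\kappa$. Define $\cG$ by \eqref{mcshane}. Then $\cG\cap B(x_0,r/2)\subset\{u>0\}$ and $F\subset\p\cG$.

Let $v$ be the $p$-capacitary potential in $\cG\cap B(x_0,r/2)$ of a small closed ball centered at $x_0\cdot(r\nu_0/L,0)$. By comparison, $u\ge cv$. For large $L$, Proposition \ref{P:lip} applies to $v$ at the scale $r/L^2$. With Lemma \ref{L:EL} it gives $\limsup_{s\to0}\theta(x,s)>0$, that is $a_+>0$, for $\cH$-a.e. $x\in F$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:rect}]
Since $\mu|_F\ll\cH$, the expansion \eqref{expansion} holds $\mu$-a.e. on $F$. By \eqref{thetas} and Lemma \ref{L:dens}(ii), $a_+>0$ at $\mu$-a.e. point of $F$.
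\end{proof}

\section{Proof of Theorems \ref{T:ur} and \ref{T:char}}\label{S:ur}

In this section $\p\Om$ is Ahlfors regular, and we use dyadic cubes on it \cite{Ch}. A cube $I$ of generation $j$ has size $\ell(I)=2^{-j}$ and a center $x_I$, with $\Delta(x_I,c\ell(I))\subset I\subset\Delta(x_I,C\ell(I))$.

We begin with a quantitative form of Lemma \ref{L:dens}(iii). For a signed measure $\pi$ on $\Hn$ put
\[
\alpha_\gamma(\pi;x,r)=r^{1-Q}\inf_{c\in\R}\ \sup_f\Big|\int f\,d(\pi-c\sigma)\Big|,
\]
where $f$ ranges over the $r^{-1}$-Lipschitz functions supported in $B(x,r/\gamma)$.

\begin{lemma}\label{L:mart}
Let $x_0\in\p\Om$, $\operatorname{diam}\Om\ge10$ and $|\pi|(\Hn)\le C_0$. Given $\gamma,\ep>0$, there is $N_0$ with the following property. For all $x\in\Delta(x_0,1)$ outside a set of $\sigma$-measure at most $\ep$, there are at most $N_0$ dyadic radii $r\le\gamma$ with $\alpha_\gamma(\pi;x,r)>\ep$. The number $N_0$ depends only on $\gamma,\ep,C_0,n$ and the regularity constant.
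\end{lemma}

\begin{proof}
We may assume $\pi\ge0$. Let $g\mapsto\hat g$ be a Borel nearest point projection to $\p\Om$, and let $\hat I=\{g\mid\hat g\in I,\ d(g)\le\ell(I)\}$. By \cite{HyK} there are boundedly many dyadic systems such that each $B(x,r/\gamma)$ lies in $\hat I$ for a cube $I$ of one of them, with $\ell(I)\approx r/\gamma$. Fix one system, restricted to the cubes of the largest relevant generation which meet $\Delta(x_0,1)$.

Let $F_j=\pi(\hat I)/\sigma(I)$ on the cubes $I$ of generation $j$, and let $\mathbb E_j$ denote averaging over these cubes. Then $F_j$ is a nonnegative supermartingale. Thus $\sup_jF_j\le L$ outside a set of measure $C/L$. For $k\ge1$ put $D_j=\mathbb E_j|F_{j+k}-F_j|$. By the Cauchy--Schwarz inequality and $\mathbb E_jF_{j+k}\le F_j$,
\[
D_j^2\le4F_j\,\mathbb E_j\big(\sqrt{F_{j+k}}-\sqrt{F_j}\big)^2\le8F_j^{3/2}\big(\sqrt{F_j}-\mathbb E_j\sqrt{F_{j+k}}\big).
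\]
The last factor is nonnegative and its integrals telescope. So the integral of $\sum_jD_j^2$ over $\{\sup_jF_j\le L\}$ is at most $CkL^{3/2}$.

Let $I$, of generation $j$, be associated with $(x,r)$ as above, and let $I'$ range over its descendants of generation $j+k$. We have $\pi(\hat I\setminus\bigcup\hat I')\le D_j(x)\sigma(I)$. An admissible $f$ is bounded by $C_\gamma$, and it oscillates by at most $C_\gamma2^{-k}$ on each $\hat I'$. Taking $c=F_j(x)$ we get
\[
\alpha_\gamma(\pi;x,r)\le C_\gamma\big(D_j(x)+2^{-k}F_j(x)\big).
\]
It remains to choose $L$, then $k$, and then $N_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ur}]
Fix $\ep>0$. We use the John--Nirenberg--Str\"omberg lemma for Carleson packing conditions \cite[Lemma IV.1.12]{DS}, whose proof is purely dyadic. By this lemma it suffices to find $c,N_0>0$ as follows: each $\Delta(y,r_0)$ contains a set of measure at least $cr_0^{Q-1}$, at every point $x$ of which $b\beta(x,r)>\ep$ for at most $N_0$ dyadic radii $r\le r_0$.

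\smallskip
\noindent\textbf{Step 1: a big piece with linear decay.} Choose $g\in\Om\cap B(y,r_0/4)$ with $d(g)\approx r_0$, and a nearest point $\hat g\in\p\Om$. We dilate by a power of $2$ so that $400K\le d(g)<800K$. Let $u$ be the Green function with pole $g$, normalized by $M(\hat g,200)=1$. The maximum principle outside $B(g,d(g)/2)$ and the Harnack inequality in $B(g,d(g))\setminus\{g\}$ give $M(\hat g,1/4)\ge c$. By Lemma \ref{L:EL} and \eqref{wA}, the ball $\Delta_0=\Delta(\hat g,1/2)$ satisfies
\[
\mu(\Delta_0)\ge c,\qquad\mu(B(\hat g,100))\le C,\qquad\mu(F)\le C\sigma(F)^\vartheta\quad\text{for }F\subset\Delta_0 .
\]
Let $E$ be the set of $x\in\Delta_0$ such that
\begin{equation}\label{twosided}
L^{-1}\le r^{1-Q}\mu(B(x,r))\le L\qquad\text{for all }0<r\le1 .
\end{equation}
By the $5r$-covering lemma, the upper bound fails on a set of $\sigma$-measure at most $C/L$. The lower bound fails on a set of $\mu$-measure at most $C/L$. For a large fixed $L$ we thus have $\mu(E)\ge c/2$, and hence $\sigma(E)\ge c'$. By Lemma \ref{L:EL}, \eqref{L} holds with a uniform $\Lambda$ and any $x_0\in E$.

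\smallskip
\noindent\textbf{Step 2: a test for flatness.} Let $\mathcal M_k$ consist of $\mu|_{B(x_0,3)}$ and the measures $\pi_{\phi_i,1/l}$ with $i\le k$ and $10\le l\le k$. We claim that there is $k$, depending only on $\ep$ and the structural constants, such that $b\beta(x,r)\le\ep$ whenever $x\in E$, $r\le1/k$ and
\begin{equation}\label{test}
e_{1/k}(x,r)\le1/k,\qquad\alpha_{1/k}(\pi;x,r)\le1/k\quad\text{for all }\pi\in\mathcal M_k .
\end{equation}

If not, we take a counterexample for each $k$ and rescale it at $(x,r)$. Along a subsequence the functions converge to some $U$, and $\mu_U\ne0$ by \eqref{twosided}. The rescaled surface measures converge to a measure $\sigma_\infty$. By Ahlfors regularity, the rescaled boundaries converge to $\operatorname{supp}\sigma_\infty$ locally in the Hausdorff sense.

For fixed $\phi$ and $\gamma$, the rescaled fields $Z_{\phi,\gamma}$ are bounded in $L^1_{loc}$, as in the proof of \eqref{Zlim}. So the almost minimizing constants $c$ in \eqref{test} stay bounded, and we may assume that each of them converges. For the measure $\mu$ this gives $\mu_U=c\,\sigma_\infty$ with $c>0$. For the other measures it then gives hypothesis (b) of Lemma \ref{L:blow}. Hypothesis (a) holds as well. Hence $\operatorname{supp}\sigma_\infty=\operatorname{supp}\mu_U$ is a vertical hyperplane. This contradicts $b\beta(x,r)>\ep$.

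\smallskip
\noindent\textbf{Step 3: counting scales.} A point $h$ contributes to $e_\gamma(x,r)$ only if $\gamma d(h)\le r\le d(h)/\gamma$. By Fubini's theorem and \eqref{sq},
\[
\int_E\ \sum_{r=2^{-j}\le1/k}e_{1/k}(x,r)\,d\sigma(x)\le C_k .
\]
By Proposition \ref{P:sq}, Lemma \ref{L:mart} applies to the finitely many measures in $\mathcal M_k$, with uniform constants. So on a subset of $E$ of measure at least $c'/2$, condition \eqref{test} fails for a bounded number of dyadic radii only. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:char}]
Theorem \ref{T:ur} gives (i)$\Rightarrow$(ii). The implication (iii)$\Rightarrow$(ii) is \cite[Proposition 5.11]{FOR}, by which an Ahlfors regular boundary with interior and exterior corkscrews satisfies the bilateral weak geometric lemma. From now on we only assume $n\ge2$ and $1<p<\infty$.

Assume (ii). Every ball centered on $\p\Om$ contains a ball $B(x,r)$, of radius comparable to its own, with $x\in\p\Om$ and $b\beta(x,r)<\ep^2$. Let $\nu$ be the normal of the approximating hyperplane. The two balls of radius $\ep r/2$ centered at $x\cdot(\pm\ep r\nu,0)$ miss $\p\Om$. If both were in $\Om$, a Harnack chain between their centers would cross the hyperplane inside $B(x,C\ep r)$, at distance at least $c\ep r$ from $\p\Om$. For small $\ep$ this is impossible. So one of the balls is exterior, and (iii) holds.

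It remains to derive (i) from (iii) and (ii). Let $u$ be a Green function. Let $I_0$ be a cube whose size is a sufficiently small multiple of its distance to the pole. For $I\subset I_0$ put $\theta(I)=M(x_I,\ell(I))/\ell(I)$. By \eqref{carleson} and Lemma \ref{L:EL}, the measure $\mu$ is doubling at these scales, and $\theta(I)^{p-1}\approx\mu(I)/\sigma(I)$. In particular $\theta$ changes by a bounded factor from a cube to its children.

\smallskip
\noindent\textbf{Step 1: a corona decomposition.} Call $I$ \emph{flat} if there is a unit vector $\nu_I$ such that a point $g\in B(x_I,\ell(I)/\ep)$ lies in $\Om$ when $\nu_I\cdot(z(g)-z(x_I))>\ep\ell(I)$, and outside $\Om$ when this number is less than $-\ep\ell(I)$. The small constant $\ep$ is fixed in Step 2. If $\p\Om$ is confined to a thin slab in a large gauge ball, which is convex, then the two corkscrew conditions put one side in $\Om$ and the other outside. So by (ii) the sum of $\sigma(I)$ over the non-flat cubes $I\subset I_0$ is at most $C_\ep\sigma(I_0)$.

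Approximating $1_\Om$ by $\min(1,d/s)1_\Om$ shows that $X1_\Om=\mathbf n\,\sigma$ with $|\mathbf n|\le C$. Let $\mathbf n_I$ be the average of $\mathbf n$ over $I$. For flat $I$, let $\mathcal L$ be the hyperplane through $x_I$ with normal $\nu_I$, and let $f=(1-d(\cdot,I)/(\sqrt\ep\,\ell(I)))^+$. Replacing $\Om$ by a half-space, we get
\[
\int f\,\mathbf n\,d\sigma=-\int_\Om Xf=\nu_I\int_{\mathcal L}f+O(\sqrt\ep\,\sigma(I)),\qquad\int_{\mathcal L}f\ge c\,\sigma(I).
\]
By the small boundary property of the cubes of \cite{Ch}, the left-hand side is $\sigma(I)(\mathbf n_I+o(1))$ as $\ep\to0$. Hence, for small $\ep$, there is $c_1>0$ such that flat cubes with $|\mathbf n_I-\mathbf n_{I'}|\le c_1$ satisfy $|\nu_I-\nu_{I'}|\le1/10$.

We now select \emph{top} cubes inductively. They are $I_0$, the non-flat cubes and their children, and each cube $I$ with $|\mathbf n_I-\mathbf n_R|>c_1$, where $R$ is the nearest top cube among its proper ancestors. By the orthogonality of the martingale differences of $\mathbf n$,
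\begin{equation}\label{pack}
\sum_{R\ \text{top}}\sigma(R)\le C\sigma(I_0).
\end{equation}
Let $\mathcal S(R)$ consist of $R$ and of the other cubes $I\subset R$ which are reached from $R$ without meeting a new top cube. If $R$ is not flat, then $\mathcal S(R)=\{R\}$. If $R$ is flat, then all $I\in\mathcal S(R)$ are flat and $|\nu_I-\nu_R|\le1/10$.

\smallskip
\noindent\textbf{Step 2: the estimate in one tree.} We claim that for each $\omega>0$ there is $c_\omega>0$ such that the cubes $I\in\mathcal S(R)$ with $\theta(I)<c_\omega\theta(R)$ cover a set of measure at most $\omega\sigma(R)$.

We may assume that $R$ is flat, $\ell(R)=1$ and $\nu_R=e_1$. Fix $c_2\le1/3$ so small that the balls $B(x_I,2c_2\ell(I))$ of disjoint cubes are disjoint. Let $\cG$ be the domain \eqref{graph} with direction $e_1$ and
\[
\psi(g)=\inf_{I\in\mathcal S(R)}\big(z_1(x_I)+\tfrac12d(g,x_I)+\tfrac12c_2\ell(I)\big).
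\]
Given $L$, we have $\cG\cap B(x_R,L^2)\subset\Om$ if $\ep$ is small. Indeed, for a point $g$ of this set there is $I\in\mathcal S(R)$ with
\[
z_1(g)-z_1(x_I)>\tfrac12(s+c_2\ell(I)),\qquad s=d(g,x_I),
\]
and in particular $s>c_2\ell(I)$. Let $I'\in\mathcal S(R)$ be the largest ancestor of $I$ with $c_2\ell(I')\le s$. Then $s\le CL^2\ell(I')$. By flatness $x_I$ is within $\ep\ell(I')$ of the hyperplane of $I'$, so
\[
\nu_{I'}\cdot(z(g)-z(x_{I'}))\ge\tfrac25s-\ep\ell(I')>\ep\ell(I').
\]
Thus $g\in\Om$. It follows that $x_I\notin\cG$. Since $x_I\exp(c_2\ell(I)X_1)\in\overline\cG$, there is $y_I\in\p\cG$ with $d(y_I,x_I)\le c_2\ell(I)$.

Let $v$ be the $p$-capacitary potential in $\cG\cap B(x_R,L^2)$ of the closed unit ball centered at $x_R\exp(LX_1)$. We fix $L$ so large that Proposition \ref{P:lip}, suitably rescaled, applies to $v$ on a surface ball containing all the sets $\p\cG\cap B(y_I,c_2\ell(I))$. We then fix $\ep$. By \eqref{carleson} and comparison, $\theta(R)\,v\le Cu$.

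Let $F$ be the union of the sets $\p\cG\cap B(y_I,c_2\ell(I))$ over the maximal cubes $I$ in the claim. These sets are disjoint, so $\cH(F)\approx\sum\sigma(I)$. By Lemma \ref{L:EL},
\[
\mu_v(F)\le C\sum\big(\theta(I)/\theta(R)\big)^{p-1}\sigma(I)\le Cc_\omega^{p-1}.
\]
For small $c_\omega$, Proposition \ref{P:lip} forces $\sum\sigma(I)\le\omega\sigma(R)$, as claimed.

\smallskip
\noindent\textbf{Step 3: conclusion.} By \eqref{pack} we can fix $\omega$ so that the exceptional sets of Step 2 have total measure at most $\sigma(I_0)/4$. We can also fix $N_0$ so that the points lying in more than $N_0$ top cubes have measure at most $\sigma(I_0)/4$. At any other point of $I_0$, all cubes $I\subset I_0$ containing the point satisfy $\theta(I)\ge c^{N_0}\theta(I_0)$. Hence
\[
\frac{d\mu}{d\sigma}\ge c\,\frac{\mu(I_0)}{\sigma(I_0)}
\]
on at least half of $I_0$. Consequently every Borel set $F\subset I_0$ with $\sigma(F)\le\sigma(I_0)/4$ has $\mu(F)\le(1-c)\mu(I_0)$.

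The same holds in every subcube of $I_0$. The usual Calder\'on--Zygmund iteration \cite{CF} then gives $\mu(F)\le C(\sigma(F)/\sigma(I_0))^\vartheta\mu(I_0)$. Since $\mu$ is doubling, (i) follows.
\end{proof}

\end{document}
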